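\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[margin=.75in]{geometry}
\usepackage[colorlinks=true,linkcolor=black,citecolor=black]{hyperref}

\renewcommand{\d}{\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\n}{\mathbf{n}}
\newcommand{\VV}{\mathbf{V}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vr}{\varrho}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

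\begin{document}
\title[Well-posedness and regularity for hydraulic fractures]{On the well-posedness and regularity for planar hydraulic fractures with positive toughness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the standard model for a planar crack that is driven through an elastic solid by a viscous fluid. The opening solves a nonlocal degenerate-parabolic equation of third order, and the front is a free boundary determined by Griffith's criterion. Earlier existence results concern self-similar solutions in plane strain, or weak solutions on which the criterion is not imposed.

\medskip

We prove that the free-boundary problem is locally well-posed for cracks of arbitrary smooth shape, both in plane strain and in a three-dimensional solid. No compatibility condition beyond Griffith's criterion is required. For positive times the front is smooth and the opening has a singular expansion to all orders, whose first three terms confirm the formal tip asymptotics. We also show that the penny-shaped crack is nonlinearly stable. The approach is modeled on Gnann's regularity theory for the thin-film equation.
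\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\subsection{Hydraulic fracture as a classical free-boundary problem}
We study a fluid-filled planar crack in an impermeable, linearly elastic solid. At time $t$ the crack occupies a bounded domain $\Omega(t)\subset\R^d$ with \emph{front} $\Gamma(t):=\partial\Omega(t)$. Here $d=2$ for a three-dimensional solid and $d=1$ in plane strain. The opening $w>0$ and the pressure $p$ obey Reynolds' lubrication equation
\begin{subequations}\label{hf}
\begin{equation}\label{hf1}
\partial_t w-\nabla\cdot\left(w^3\nabla p\right)=\Sigma\quad\mbox{in }\Omega(t),
\end{equation}
where $\Sigma$ is a given injection rate. The elastic response of the solid is \emph{nonlocal}:
\begin{equation}\label{hf2}
p=\Lambda w\ \mbox{ in }\Omega(t),\qquad w=0\ \mbox{ in }\R^d\setminus\Omega(t),\qquad\mbox{where }\Lambda:=(-\Delta)^{1/2}.
\end{equation}
\emph{Griffith's criterion} requires the stress intensity factor to equal the toughness of the solid. We assume that the toughness is positive, so that in suitable units
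\begin{equation}\label{hf3}
w\big/\sqrt{\operatorname{dist}(\cdot,\Gamma(t))}\to1\quad\mbox{at }\Gamma(t).
\end{equation}
Lastly, the front travels with the fluid. Its velocity $V$ in the direction of the outer normal $\nu$ is
\begin{equation}\label{hf4}
V=-\lim w^2\,\nabla p\cdot\nu\quad\mbox{at }\Gamma(t).
\end{equation}
\end{subequations}

\medskip

Problem \eqref{hf} goes back to \cite{kz,gk,ss}. It is the basic model for hydraulic fracturing and for magma-driven cracks, and the large formal and numerical literature is reviewed in \cite{det}. Rigorous results are few. Imbert and Mellet constructed self-similar solutions for $d=1$ \cite{im2}. They also constructed weak solutions of \eqref{hf1} on a fixed interval, with a spectral half Laplacian and without condition \eqref{hf3} \cite{im1}. That theory has since been extended to other exponents and to propagation estimates, see \cite{tar,st} and the references there. Variational evolutions with a spatially constant pressure are treated in \cite{adt}. To our knowledge, neither existence for general data nor uniqueness has been established for \eqref{hf}, even for $d=1$. We prove both for $d=1$ and $d=2$.

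\subsection{Transformations}\label{ss:trafo}
Fix a bounded connected reference domain $\Omega\subset\R^d$ with smooth boundary $\Gamma$, and let $\Sigma\in C_c^\infty(\Omega)$. We view $\R^d$ as the boundary $\{z=0\}$ of $\HH:=\R^d\times(0,\infty)$. Let $x$ be the signed distance to $\Gamma$ in $\R^d$, positive in $\Omega$, and let $y$ be the arc length of the nearest point of $\Gamma$. We write $\n:=-\nabla x$ and denote the curvature by $\kappa(y)$, so that the metric near $\Gamma$ is\footnote{If $d=1$, then $\Gamma$ consists of two points. All formulas remain valid with $\partial_y=0$, $\kappa=0$, and $H^\gamma(\Gamma)=\R^2$.}
\[
\d x^2+m^2\d y^2+\d z^2,\qquad m:=1-\kappa x.
\]
We introduce polar coordinates $x+iz=\vr e^{i\theta}$ with $0\le\theta\le\pi$. The number $\delta>0$ is so small that these coordinates are valid, and $\Sigma$ vanishes, in the tube $\{\vr<5\delta\}$. Outside the tube we continue $\vr$ as a regularized distance to $\Gamma$. Note that $\vr=x$ in $\Omega$ near $\Gamma$.

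Let $\chi$ be smooth with $\chi=1$ on $[0,\delta]$ and $\chi=0$ on $[2\delta,\infty)$. We set
\[
D:=\vr\,\partial_\vr,\qquad Z:=\chi(\vr/2)\,\partial_y,\qquad B:=(1-\partial_y^2)^{1/2},\qquad Ec:=\chi(\vr B)c.
\]
Thus $E$ extends a function $c$ on $\Gamma$ by smoothing it on the scale $\vr$. We describe the front as the normal graph of a function $h(t,y)$ and define the second unknown $v$ through
\begin{equation}\label{trafo}
X:=\mathrm{id}+\big(Eh-xE(\mu_h-1)\big)\n,\qquad \mu_h:=\sqrt{1+\frac{(\partial_yh)^2}{(1+\kappa h)^2}},\qquad w\circ X=\vr^{1/2}+v\ \mbox{ in }\Omega.
\end{equation}
The term with $\mu_h$ makes $X$ preserve the distance to the front to leading order. Hence \eqref{hf3} becomes the linear condition $v=o(\vr^{1/2})$. With $\Lambda_Xg:=(\Lambda(g\circ X^{-1}))\circ X$ and
\begin{equation}\label{aeV}
G:=(\nabla X)^{-1},\quad a:=1+\vr^{-1/2}v,\quad e:=G^T\left(\tfrac12\nabla\vr+\vr^{1/2}\nabla v\right),\quad \VV:=-a^2\vr\,\Lambda_X\big(\vr^{-1/2}e\big),
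\end{equation}
we have $(\nabla w)\circ X=\vr^{-1/2}e$ and $\VV=-(w^2\nabla p)\circ X$. We will see in Section~\ref{ss:nonest} that the limit in \eqref{hf4} exists as a trace and gives $V=\pi^{-1}(v/\vr)|_\Gamma$. By the chain rule, \eqref{hf} is then equivalent to the Cauchy problem
\begin{equation}\label{cauchy}
\partial_t\Xi=\cF(\Xi),\qquad \Xi|_{t=0}=\Xi^{(0)},
\end{equation}
for $\Xi:=(h,v)$, where
\begin{subequations}\label{defF}
\begin{align}
\cF_1&:=\pi^{-1}\mu_h\,(v/\vr)|_\Gamma,\\
\cF_2&:=\vr^{-1/2}\Big(e\cdot\big(X'(h)\cF_1-\VV\big)-a\operatorname{tr}\big(\vr\nabla\VV\,G\big)\Big)+\Sigma,\label{defF2}
\end{align}
\end{subequations}
and $X'(h)$ is the derivative of $X$ with respect to $h$.

\subsection{Notation}
We write $f\lesssim g$ if $f\le Cg$, where $C$ may depend on the reference configuration and on the indices of the spaces involved. Functions on $\Omega$ are extended by zero before $\Lambda$ is applied, and the result is restricted to $\Omega$. Recall that $\Lambda u=-\partial_zU|_\Omega$, where $U$ is the Poisson extension of $u$ to $\HH$. Whenever we state that a linear expression belongs to a space, the corresponding estimate is included. Spaces are complexified in spectral arguments.

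\subsection{Weighted $L^2$-norms}
Cover $\Omega$, respectively $\overline\HH\setminus\Gamma$, by a Whitney family of balls and half balls $Q$, whose radii $r_Q$ are comparable to their distance to $\Gamma$. Let $\|u\|_{k,Q}$ be the $H^k$-norm of $u$ on $Q$ after $Q$ has been dilated to unit size. For $k,\alpha\in\R$ the space $H_{k,\alpha}$ is defined by the norm
\[
|u|_{k,\alpha}^2:=\sum_Q r_Q^{d-1}\min(r_Q,1)^{-2\alpha}\|u\|_{k,Q}^2 .
\]
Near $\Gamma$ and for $k\in\N_0$, this is equivalent to
\[
\sum_{i+j\le k}\iint\vr^{-2\alpha}\big|D^i(\vr\partial_y)^ju\big|^2\,\frac{\d\vr}{\vr}\,\d y ,
\]
with derivatives and an integration in $\theta$ added in the case of $\HH$. So $\alpha$ measures the decay at the front and $k$ the regularity away from it. The space $\mathring H_{k,\alpha}$ consists of those $U\in H_{k,\alpha}(\HH)$ that vanish on $\R^d\setminus\overline\Omega$.

We use the following standard facts, cf.~\cite{lot}. Smooth functions with bounded support away from $\Gamma$ are dense. Complex interpolation acts affinely on $(k,\alpha)$. The dual of $H_{k,\alpha}(\Omega)$ is $H_{-k,-1-\alpha}(\Omega)$, and on $\Omega$ an embedding that lowers both indices is compact. For $k>\frac12$ the trace space of $\mathring H_{k,\alpha}$ is $H_{k-1/2,\alpha}(\Omega)$. By \emph{local regularity} we mean the summation of the usual elliptic estimates over the $Q$, which raises $k$ and keeps $\alpha$.

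Functions with boundary values are collected in
\[
T_{k,\gamma}:=E\,H^\gamma(\Gamma)\oplus H_{k,\gamma}\qquad(k\ge0,\ 0<\gamma<1),
\]
and we call $c$ the \emph{trace} of $Ec+\tilde u$. The spaces for \eqref{cauchy} are
\[
Y:=\vr\,T_{3,1/4}(\Omega),\qquad \cX_1:=H^{7/4}(\Gamma)\times Y,\qquad \cX_0:=H^{1/4}(\Gamma)\times H_{0,-1/4}(\Omega).
\]
For example, $Y$ contains $\vr\, b_1+\vr^{3/2}b_2$ for all $b_1,b_2\in C^3(\overline\Omega)$. It is understood throughout that $h$ lies in a small ball of $H^{7/4}(\Gamma)$, on which \eqref{trafo}--\eqref{defF} are defined.

\section{The main results}
\subsection{Well-posedness, regularity, and stability}
A formal computation indicates what to expect. On the half line $\Lambda x^\lambda=\lambda\cot(\pi\lambda)x^{\lambda-1}$, so the leading term $x^{1/2}$ of $w$ creates no singular pressure. Condition \eqref{hf4} forces $p\approx V\ln x$, which corresponds to a term $\pi Vx$ in $w$. The nonlinearity then puts a term $x^{1/2}$ into $p$, and this resonates with the zero $\lambda=\frac32$. A moving front therefore carries half-integer powers and logarithms. None of the resonant terms needs to be present initially:

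\begin{theorem}\label{th:wp}
Let $d\in\{1,2\}$, and let $\Omega$ and $\Sigma$ be as in Section~\ref{ss:trafo}. Suppose that $v_*\in Y$ is Lipschitz continuous and that $w_*:=\vr^{1/2}+v_*>0$ in $\Omega$. Set $\Xi_*:=(0,v_*)$. Then there are $T,\eps>0$ such that for $\|\Xi^{(0)}-\Xi_*\|_{\cX_1}<\eps$ problem \eqref{cauchy} has exactly one solution
\[
\Xi\in C([0,T];\cX_1)\cap C^1([0,T];\cX_0).
\]
It depends smoothly on $\Xi^{(0)}$, its opening is positive in $\Omega(t)$, and
\begin{equation}\label{weights}
t^{i+j}\partial_t^iZ^j\Xi\in C([0,T];\cX_1)\quad\mbox{for all }i,j\in\N_0 .
\end{equation}
If $Z\Xi^{(0)}\in\cX_1$, then also $Z\Xi\in C([0,T];\cX_1)$.
\end{theorem}

The choice $\Xi^{(0)}=\Xi_*$ is allowed, so there is no smallness or symmetry assumption on the initial crack.

\begin{theorem}\label{th:exp}
For the solution of Theorem~\ref{th:wp} and $0<t\le T$, the front is a smooth hypersurface of space-time, and $w$ is smooth inside the crack. Let $x$ now denote the distance to $\Gamma(t)$, and let $y$ label the nearest point of $\Gamma(t)$. There are smooth functions $w_{j,l}(t,y)$, finitely many for each $j$, such that for every $N_0\in\N$
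\begin{equation}\label{expansion}
w=\sum_{j=1}^{N_0}\sum_{l\ge0}w_{j,l}(t,y)\,x^{j/2}(\ln x)^l+O\big(x^{N_0/2+1/4}\big)\quad\mbox{as }x\searrow0 .
\end{equation}
The bound on the remainder is locally uniform in $t>0$ and persists under any number of derivatives $\partial_t$, $\partial_y$, $x\partial_x$. Moreover, with a smooth function $p_0(t,y)$,
\begin{subequations}\label{tip}
\begin{align}
w&=x^{1/2}+\pi Vx+\tfrac83V^2x^{3/2}\ln x+O\big(x^{3/2}\big),\\
p&=V\ln x+p_0-4\pi V^2x^{1/2}+O\big(x^{3/4}\big).
\end{align}
\end{subequations}
\end{theorem}

For $d=2$ and $\Sigma=0$, the \emph{penny-shaped cracks}
\begin{equation}\label{penny}
w=\sqrt{\big(R^2-|\cdot-\xi|^2\big)_+\big/(2R)},\qquad R>0,\ \xi\in\R^2,
\end{equation}
have constant pressure and are stationary solutions.

\begin{theorem}\label{th:stab}
Let $d=2$ and $\Sigma=0$, let $\Omega$ be the unit disc, and let $w_*$ be given by \eqref{penny} with $R=1$ and $\xi=0$. If $\|\Xi^{(0)}-\Xi_*\|_{\cX_1}$ is sufficiently small, the solution exists for all $t\ge0$ and stays close to $\Xi_*$. It converges exponentially in $\cX_1$ to a penny-shaped crack.
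\end{theorem}

\subsection{Discussion}
The terms displayed in \eqref{tip} were found formally for a semi-infinite straight crack moving at constant speed \cite{gd,gda}. Theorem~\ref{th:exp} shows that they are also correct for curved and unsteady fronts, where they depend on the local speed alone.

\medskip

Our starting point is Gnann's work \cite{g} on the thin-film equation, which builds on \cite{ggko}. Two ideas are taken from there. Singular terms are eliminated by polynomials in the scaling-invariant derivative $D$ and recovered by Hardy's inequality. Time derivatives carrying weights in $t$ are then traded for further terms of the spatial expansion, so that the data need not be well prepared. For other contact-line problems with local operators we refer to \cite{kn,deg,gp,gklms}.

Because $\Lambda$ is nonlocal and the front is a curve, coercivity cannot be read off from the zeros of a polynomial as it is in \cite{g}. We use instead a form modeled on the second variation of Griffith's energy. Its boundary part is the first-order operator that Rice found for perturbed crack fronts \cite{rice,gr}. The energy space is too weak for the nonlinearity, and the main step is to identify $\cX_0$ and $\cX_1$ within the scale generated by this form. The time weights \eqref{weights} are obtained by the parameter trick of Angenent \cite{ang}, see also \cite{eps}. For this reason $T$ and $\eps$ do not depend on $N_0$.

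\medskip

As in \cite{im2}, we impose \eqref{hf3} as an equality, which lets the front move in both directions. Real cracks in rock do not heal, and for them \eqref{hf} applies while $V\ge0$. If $Z\Xi^{(0)}\in\cX_1$, then $V\in C([0,T];H^{5/4}(\Gamma))$ is continuous. A front that initially advances everywhere thus continues to do so for some time, and our solution also solves the irreversible problem. Theorem~\ref{th:stab} concerns the reversible law. We do not treat arrested fronts, zero toughness, fluid lag, leak-off, or point sources.

\subsection{Outline}
Section~\ref{sec:lin} treats the linearized problem. Its result is Proposition~\ref{prop:lin}, which states that the principal part generates an analytic semigroup. In Section~\ref{sec:non} we deduce Theorem~\ref{th:wp} from this and from the properties of $\cF$ collected in Proposition~\ref{prop:non}. We then prove these properties, and finally Theorems~\ref{th:exp} and~\ref{th:stab}.

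\section{The linear problem}\label{sec:lin}
Throughout this section $w_*$ is as in Theorem~\ref{th:wp}. To leading order, a variation $(h,v)$ changes the opening by
\[
\omega=\Psi(h,v):=\tfrac12\vr^{-1/2}Eh+v .
\]
The map $\Psi$ identifies $\cX_0$ and $\cX_1$ with
\[
\cY_0:=\vr^{-1/2}T_{0,1/4}\qquad\mbox{and}\qquad\cY_1:=\vr^{-1/2}EH^{7/4}(\Gamma)\oplus Y .
\]

\begin{proposition}\label{prop:lin}
The operator $\cL\omega:=\nabla\cdot(w_*^3\nabla\Lambda\omega)$ is bounded from $\cY_1$ to $\cY_0$. With domain $\cY_1$ it generates an analytic semigroup on $\cY_0$.
\end{proposition}

\subsection{Hardy's inequality and properties of the norms}
Let $L^2_\alpha$ be the space of Hilbert-space-valued functions on $(0,\infty)$ with $\|f\|_\alpha^2:=\int_0^\infty\vr^{-2\alpha}|f|^2\frac{\d\vr}\vr<\infty$. Part (a) of the next lemma is a variant of \cite[Prop.~3.1]{g}, and part (b) is a special case of Kondrat'ev's theory \cite{kon}.

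\begin{lemma}\label{lem:hardy}
Let $\alpha_1<\alpha_2$.
\begin{itemize}
\item[(a)] Let $P$ be a polynomial with simple real zeros different from $\alpha_1$ and $\alpha_2$. If $f\in L^2_{\alpha_1}$ and $P(D)f\in L^2_{\alpha_2}$, then $f=\sum_\lambda f_\lambda\vr^\lambda+\tilde f$, where $\lambda$ runs through the zeros of $P$ in $(\alpha_1,\alpha_2)$ and $\|\tilde f\|_{\alpha_2}\le|P(\alpha_2)|^{-1}\|P(D)f\|_{\alpha_2}$.
\item[(b)] Let $\alpha_1\ge0$ and $\alpha_1,\alpha_2\notin\frac12+\N_0$. Suppose that, near $\Gamma$, we have $U\in\mathring H_{2,\alpha_1}$, and that $(D^2+\partial_\theta^2)U$ and $\partial_\theta U|_{\theta=0}$ belong to $H_{0,\alpha_2}$. Then there are $\sigma_\lambda\in L^2(\Gamma)$ with
\[
U-\sum_{\lambda\in(\frac12+\N_0)\cap(\alpha_1,\alpha_2)}\sigma_\lambda(y)\,\vr^\lambda\cos\lambda\theta\in H_{0,\alpha_2}\quad\mbox{near }\Gamma .
\]
\end{itemize}
\end{lemma}
\begin{proof}
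(a) We have $|P(\alpha_2+i\tau)|\ge|P(\alpha_2)|$ for real $\tau$. The Fourier transform in $\ln\vr$ therefore yields a solution of $P(D)\tilde f=P(D)f$ with the stated bound. The difference $f-\tilde f$ is a combination of powers. It lies in $L^2_{\alpha_1}$ near $0$ and in $L^2_{\alpha_2}$ near $\infty$, so only exponents in $(\alpha_1,\alpha_2)$ occur.

(b) We cut $U$ off in $\vr$. The functions $\cos\lambda\theta$ with $\lambda\in\frac12+\N_0$ form an orthogonal basis of $L^2(0,\pi)$, and $U_\lambda:=\int_0^\pi U\cos\lambda\theta\,\d\theta$ solves
\[
(D^2-\lambda^2)U_\lambda=\big((D^2+\partial_\theta^2)U\big)_\lambda+\partial_\theta U|_{\theta=0}.
\]
Apply (a) and sum, using $\sum_\lambda|\lambda^2-\alpha_2^2|^{-2}<\infty$.
\end{proof}

\begin{lemma}\label{lem:spaces}
The following holds on $\Omega$ and on $\HH$.
\begin{itemize}
\item[(a)] Let $\phi$ be a Schwartz function on $[0,\infty)$ with $\phi(\tau)=O(\tau^j)$ at $0$, where $j\in\N_0$. If $c\in H^\gamma(\Gamma)$ and $\gamma<j$, then $\phi(\vr B)c\in H_{k,\gamma}$ in the tube, for all $k$. Furthermore, $Ec\in H_{k,\gamma}$ if $\gamma<0$, $\vr\nabla Ec\in H_{k,\gamma}$ if $\gamma<1$, and $c-Ec\in H_{0,\gamma}$ in the tube if $\gamma>0$.
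\item[(b)] Let $k\in\N_0$ and $0<\gamma<1$. Then $f\in T_{k,\gamma}$ if and only if $f\in H_{k,-1/4}$ and $\vr\nabla f\in H_{k-1,\gamma}$.
\item[(c)] Let $k\ge2$ be an integer, $0\le l\le k$, and $\frac12<\gamma<1$. Then $T_{k,\gamma}$ is an algebra, its elements multiply $H_{l,\alpha}$ and $T_{l,1/4}$, and traces multiply. In addition,
\begin{equation}\label{products}
T_{k,1/4}\cdot H_{l,\alpha}\subset H_{l,\alpha-1/4},\qquad T_{k,1/4}\cdot T_{l,1/4}\subset H_{l,-1/8}.
\end{equation}
\end{itemize}
\end{lemma}
\begin{proof}
(a) On a Fourier mode in $y$, the operator $B$ is a number $\beta\ge1$, and $\|\phi(\vr\beta)\|_\gamma=\beta^\gamma\|\phi\|_\gamma$. The operators $D$ and $\vr\partial_y$ replace $\phi(\tau)$ by $\tau\phi'(\tau)$ and by a bounded multiple of $\tau\phi(\tau)$. For the last claim, note that $\|1-\chi\|_\gamma<\infty$ if $\gamma>0$.

(b) Necessity follows from (a). For the converse let first $k\ge1$. On $\HH$, Poincar\'e's inequality allows us to replace $f$ near $\Gamma$ by its mean in $\theta$. Lemma~\ref{lem:hardy}(a) with $P(D)=D$ gives $c\in L^2(\Gamma)$ such that $f-c\in H_{0,\gamma}$ near $\Gamma$. Integrating each Fourier mode over $\frac\delta2<\vr\beta<\delta$, we find
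\begin{equation}\label{trace}
\|c\|_{H^\gamma}\lesssim\|c\|_{L^2}+|f-c|_{0,\gamma}+|\vr\partial_yf|_{0,\gamma},
\end{equation}
with norms over $\{\vr<\delta\}$. Now (a) yields $f-Ec\in H_{k,\gamma}$. If $k=0$, let $f_Q$ be the mean of $f$ on $Q$ and $(\varphi_Q)$ a subordinate partition of unity. Ne\v{c}as' inequality $\|f-f_Q\|_{0,Q}\lesssim\|r_Q\nabla f\|_{-1,Q}$ shows that $\tilde f:=\sum_Qf_Q\varphi_Q$ satisfies $f-\tilde f\in H_{0,\gamma}$ and $\vr\nabla\tilde f\in H_{0,\gamma}$. The first case applies to $\tilde f$.

(c) For $f\in T_{k,\gamma}$, $b\in T_{l,1/4}$, and $r\lesssim1$ we have
\begin{equation}\label{L4}
\sup_Q\|f\|_{k,Q}\lesssim\|f\|_{T_{k,\gamma}},\qquad\sum_{r\le r_Q<2r}r^{d-1}\|b\|_{l,Q}^4\lesssim\|b\|_{T_{l,1/4}}^4 .
\end{equation}
For the parts with zero trace this follows from the definition of the norms and $d\le2$. For the extended traces it follows from $H^\gamma(\Gamma)\subset L^\infty$ and $H^{1/4}(\Gamma)\subset L^4$. In particular $\|b\|_{l,Q}\lesssim r_Q^{-1/4}$. On each $Q$ we have $H^k\cdot H^l\subset H^l$. This gives the action on $H_{l,\alpha}$ and, with the Cauchy--Schwarz inequality on each dyadic scale, \eqref{products}. The other claims follow from (b) and the product rule, because $Ec\,\vr\nabla f\in H_{k-1,\gamma-1/4}\subset H_{k-1,1/4}$ for $c\in H^{1/4}$. Traces multiply since $f$ is H\"older continuous up to $\Gamma$.
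\end{proof}

By \eqref{products}, the elements of $\vr^{1/2}T_{2,1/4}$ multiply $T_{l,1/4}$ into $H_{l,3/8}$ for $l\le2$. Writing $w_*^3=\vr^{3/2}a_*^3$, we deduce that
\begin{equation}\label{divergence}
\vr\nabla q\in T_{1,1/4}\quad\Longrightarrow\quad\nabla\cdot(w_*^3\nabla q)\in\cY_0\ \mbox{ and }\ q\in H_{2,-1/8}.
\end{equation}
The last conclusion is Hardy's inequality, and its estimate includes an interior norm of $q$.

\subsection{The elasticity operator}

\begin{lemma}\label{lem:iso}
Let $k\ge2$. The maps
\begin{align*}
U&\mapsto(\vr^2\Delta U,\,U|_\Omega),&\mathring H_{k,\alpha}&\to H_{k-2,\alpha}(\HH)\times H_{k-1/2,\alpha}(\Omega),&&|\alpha|<1,\\
U&\mapsto(\vr^2\Delta U,\,\vr\partial_zU|_\Omega),&\mathring H_{k,\alpha}&\to H_{k-2,\alpha}(\HH)\times H_{k-3/2,\alpha}(\Omega),&&|\alpha|<\tfrac12,
\end{align*}
are isomorphisms. Their inverses for different $\alpha$ are consistent.
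\end{lemma}
\begin{proof}
In the first case we subtract an extension of the Dirichlet data and put $\lambda_0=1$. In the second case we put $\lambda_0=\frac12$. Poincar\'e's inequality in $\theta$ gives
\[
\lambda_0^2\int_{\vr<\eps}\vr^{-2}U^2\le(1+C\eps)\int|\nabla U|^2 .
\]
Together with Poincar\'e's inequality on large hemispheres and on the region in between, this shows that $\|\nabla U\|_{L^2}$ is an equivalent norm on $\mathring H_{1,0}$. With $\eta:=\min(\vr,\eps)^{-\alpha}$ we have
\[
\int\nabla U\cdot\nabla(\eta^2U)=\int|\nabla(\eta U)|^2-\alpha^2\int_{\vr<\eps}\vr^{-2}(\eta U)^2\gtrsim|U|_{1,\alpha}^2
\]
if $|\alpha|<\lambda_0$ and $\eps$ is small. The Lax--Milgram lemma and local regularity give the isomorphisms. Consistency holds because the spaces are nested.
\end{proof}

The singular terms at the front are described by
\[
S_{\pm1/2}:=\vr^{\pm1/2}\cos\tfrac\theta2,\qquad S_0:=1-\tfrac\theta\pi .
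\]
These functions are harmonic in $(x,z)$ and vanish at $\theta=\pi$. At $\theta=0$ we have $\partial_zS_{\pm1/2}=0$ and $-\vr\partial_zS_0=\frac1\pi$.

Let $\gamma\in\{\frac58,\frac34\}$. We call a $C^1$-diffeomorphism $X$ of $\overline\HH$ \emph{$\gamma$-admissible} if it is the identity for $\vr\ge4\delta$, preserves $z$, satisfies $\partial_zX=\nabla z$ on $\{z=0\}$ and $|G^T\nabla x|=1$ on $\Gamma$, and if $\nabla X-I$ is sufficiently small in $T_{4,\gamma}$. It transforms Laplace's equation into $\nabla\cdot A\nabla W=0$, where $A:=\det(\nabla X)GG^T$ obeys $A-I\in T_{4,\gamma}$ and the linear conditions
\begin{equation}\label{conformal}
A\nabla x\cdot\nabla x=A\nabla z\cdot\nabla z,\qquad A\nabla x\cdot\nabla z=0\qquad\mbox{on }\Gamma .
\end{equation}

\begin{lemma}\label{lem:dtn}
If $X$ is $\gamma$-admissible, then $\vr\Lambda_X:T_{2,1/4}\to T_{1,1/4}$ is bounded and $(\vr\Lambda_Xg)|_\Gamma=\frac1\pi g|_\Gamma$. If $\gamma=\frac34$, then $\vr\Lambda_X:\vr^{-1/2}T_{2,3/4}\to H_{1,1/4}$ is bounded as well. Both operators are analytic functions of $A$.
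\end{lemma}
\begin{proof}
Denote the expressions in \eqref{conformal} by $A^{xx}$, $A^{zz}$, and $A^{xz}$. For $S=S_\lambda$ we have
\[
\nabla\cdot A\nabla S=(\nabla\cdot A)\cdot\nabla S+(A^{xx}-A^{zz})\partial_x^2S+2A^{xz}\partial_x\partial_zS+(A:\nabla^2x)\,\partial_xS .
\]
The two middle coefficients have zero trace, so $\vr^{2-\lambda}\nabla\cdot A\nabla S_\lambda\in H_{3,\gamma}$ in the tube. With Lemma~\ref{lem:spaces} we obtain
\begin{equation}\label{residual}
\vr^2\nabla\cdot A\nabla(S_\lambda Ec)\in H_{3,\lambda+\gamma'}\quad\mbox{for }c\in H^{\gamma'}(\Gamma),\ \gamma'\in\{\tfrac14,\gamma\}.
\end{equation}
Write $g=\vr^\lambda Ec+\tilde g$ with $\tilde g\in H_{2,1/4}$, where $(\lambda,\gamma')$ is $(0,\frac14)$ or $(-\frac12,\frac34)$. By Lemma~\ref{lem:iso} and a Neumann series there is $\tilde W\in\mathring H_{5/2,1/4}$, analytic in $A$, such that $W:=S_\lambda Ec+\tilde W$ solves $\nabla\cdot A\nabla W=0$ and $W|_\Omega=g$. On $\Omega$, the function $-\vr\partial_zW$ equals $\frac1\pi Ec$, respectively $0$, up to an element of $H_{1,1/4}$.

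It remains to show that $W\circ X^{-1}$ is the Poisson extension of $g\circ X^{-1}$. Let $\tilde\vr$ be the distance to $X(\Gamma)$. Both functions are $O(\tilde\vr^{-1/2})$ near $X(\Gamma)$ and tend to zero at infinity. Their difference is harmonic and vanishes on $\R^d\setminus X(\Gamma)$. By odd reflection it is $O(z\tilde\vr^{-3/2})$ near $X(\Gamma)$. The Poisson integral $\Pi$ of the surface measure of $X(\Gamma)$ satisfies $\Pi\gtrsim z\tilde\vr^{-2}$ there. The maximum principle on $\{\tilde\vr>\eps\}$ bounds the difference by $C\eps^{1/2}\Pi$, and we let $\eps\searrow0$.
\end{proof}

For $X=\mathrm{id}$, the lemma and $\nabla\Lambda u=\Lambda\nabla u$ show that $\vr\nabla\Lambda u\in T_{1,1/4}$ whenever
\begin{equation}\label{uform}
u=\vr^{1/2}E\sigma+v\quad\mbox{with }\sigma\in H^{3/4}(\Gamma)\mbox{ and }v\in Y .
\end{equation}
For the more singular part of $\omega$ we use an approximation of Bueckner's weight functions \cite{bue}. Given $\ell$ on $\Gamma$, we set
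\[
M\ell:=\chi(\vr)\,m^{-1/2}S_{-1/2}\,e^{-\vr B}\ell,\qquad N:=B-\tfrac\kappa2 ,
\]
and we denote the restriction of $M\ell$ to $\Omega$ by the same symbol. Note that $\partial_zM\ell=0$ on $\Omega$.

\begin{lemma}\label{lem:lift}
Let $k\in\N_0$.
\begin{itemize}
\item[(a)] If $\ell\in H^\gamma$ with $0<\gamma<1$, then $M\ell-\vr^{-1/2}E\ell\in H_{k,\gamma-1/2}(\Omega)$ and $\vr^2\Delta M\ell\in H_{k,\gamma+1/2}(\HH)$.
\item[(b)] If $\ell\in H^{7/4}$, then $M\ell-\vr^{-1/2}E\ell+\vr^{1/2}EN\ell\in H_{k,5/4}(\Omega)$.
\item[(c)] If $\ell\in H^{3/4}$, then $\vr\nabla\Lambda M\ell\in H_{1,1/4}(\Omega)$.
\item[(d)] If $\ell\in H^{1/2}$, and $u$ is as in \eqref{uform} with Poisson extension $U$, then
\begin{equation}\label{green}
\int_\Omega\Lambda u\;M\ell=\frac\pi2\int_\Gamma\sigma\ell-\int_\HH U\,\Delta M\ell .
\end{equation}
\end{itemize}
\end{lemma}
\begin{proof}
The statements on $\Omega$ in (a) and (b) follow from Lemma~\ref{lem:spaces} and
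\[
m^{-1/2}=1+\tfrac\kappa2x+O(x^2),\qquad e^{-\tau}-\chi(\tau)=O(\tau),\qquad e^{-\tau}-(1-\tau)\chi(\tau)=O(\tau^2).
\]
The function $S_{-1/2}e^{-\vr B}\ell$ is annihilated by $\partial_x^2+\partial_z^2-B^2$, and
\[
m^{1/2}\Delta\,m^{-1/2}=\partial_x^2+\partial_z^2-B^2+c_2\,x\partial_y^2+c_1\,x\partial_y+c_0
\]
with smooth coefficients $c_j$. Now Lemma~\ref{lem:spaces}(a) gives the rest of (a).

(c) Let $\tilde W\in\mathring H_{4,3/4}$ solve $\Delta\tilde W=\Delta M\ell$ and $\tilde W|_\Omega=0$. As in the previous proof, $M\ell-\tilde W$ is the Poisson extension of $M\ell|_\Omega$. Hence $\Lambda M\ell=\partial_z\tilde W$. A horizontal derivative $\partial_i\tilde W\in\mathring H_{3,-1/4}$ has zero Dirichlet data, and $\vr^2\Delta\partial_i\tilde W\in H_{1,1/4}$ by (a). Lemma~\ref{lem:iso} gives $\partial_i\tilde W\in H_{3,1/4}$, which implies (c).

(d) By density we may take $\ell$ smooth. Since $Y\subset H_{3,3/4}$, Lemma~\ref{lem:iso} and \eqref{residual} give $U-S_{1/2}E\sigma\in\mathring H_{2,3/4}$. We apply Green's identity to $U$ and $M\ell$ on $\{\vr>\eps\}$. Along a sequence $\eps\searrow0$, the contribution of $\{\vr=\eps\}$ is
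\[
\int_\Gamma\int_0^\pi\big(M\ell\,DU-U\,DM\ell\big)\,m\,\d\theta\,\d y\to\int_\Gamma\sigma\ell\int_0^\pi\cos^2\tfrac\theta2\,\d\theta=\frac\pi2\int_\Gamma\sigma\ell .\qedhere
\]
\end{proof}

\subsection{Elliptic regularity}
By Hardy's inequality, $\int_\Omega(|q|^2+w_*^3|\nabla q|^2)$ is the square of an equivalent norm on $H_{1,-1/4}(\Omega)$. The corresponding Riesz isomorphism is
\[
\cJ:=1-\nabla\cdot w_*^3\nabla:\ H_{1,-1/4}(\Omega)\to\cH:=H_{-1,-3/4}(\Omega).
\]
We now invert $\cJ$ and $\Lambda$ on more regular data.

\begin{lemma}\label{lem:lub}
If $f\in\cY_0$, then $q:=\cJ^{-1}f$ satisfies $\vr\nabla q\in T_{1,1/4}$, and the trace of $\vr\nabla q$ is normal to $\Gamma$.
\end{lemma}
\begin{proof}
Since $v_*$ is Lipschitz, $|a_*-1|+|\vr\nabla a_*|\lesssim\vr^{1/2}$. Local regularity gives $q\in H_{2,-1/4}$. We multiply $\cJ q=f$ by $-\vr^{1/2}a_*^{-3}$. Each term that contains $a_*-1$, $\nabla a_*$, the curvature, or the undifferentiated $q$ gains at least a factor $\vr^{1/2}$. Therefore $\tilde q:=\chi(\vr)q$ solves
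\begin{equation}\label{model}
\big(D^2+\tfrac12D-\vr^2B^2\big)\tilde q=Ec+F\quad\mbox{with }c\in H^{1/4}(\Gamma),\ F\in H_{0,1/4}.
\end{equation}
Consider a single Fourier mode, on which $B=\beta$. Testing with $\tilde q$ in $L^2_{-1/4}$ produces $\|D\tilde q\|_{-1/4}^2+\|\vr\beta\tilde q\|^2_{-1/4}$. By Hardy's inequality,
\[
\|(1+\vr\beta)\tilde q\|_{-1/4}\lesssim\|(1+\vr\beta)^{-1}(Ec+F)\|_{-1/4}\lesssim\beta^{-1/4}|c|+\beta^{-1/2}\|F\|_{1/4}.
\]
Hence $\|\vr\beta\tilde q\|_{1/4}=\beta^{1/2}\|(\vr\beta)^{1/2}\tilde q\|_{-1/4}\lesssim\beta^{1/4}|c|+\|F\|_{1/4}$. Summation over the modes gives $\partial_y\tilde q\in H_{0,-3/4}$.

The $y$-derivative of the right-hand side of \eqref{model} lies in $H_{-1,-3/4}$, so local regularity improves this to $\vr\partial_y\tilde q\in H_{1,1/4}$. Equation \eqref{model} now reads
\[
\big(D+\tfrac12\big)(D\tilde q-2Ec)\in H_{0,1/4}.
\]
By Lemma~\ref{lem:hardy}(a) with $\alpha_1=-\frac14$ and $\alpha_2=\frac14$, the function $D\tilde q-2Ec$ and its $D$-derivative lie in $H_{0,1/4}$. Its $\vr\partial_y$-derivative has been bounded already. Thus $D\tilde q-2Ec\in H_{1,1/4}$.
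\end{proof}

The next lemma is a weighted version of the edge decomposition for cracks, cf.~\cite{cs}.

\begin{lemma}\label{lem:elast}
Let $q$ be as in Lemma~\ref{lem:lub}. If $U\in\mathring H_{1,0}$ is harmonic and $-\partial_zU=q$ weakly on $\Omega$, then $u:=U|_\Omega$ has the form \eqref{uform}.
\end{lemma}
\begin{proof}
Let $b\nabla x$ be the trace of $\vr\nabla q$. By Lemma~\ref{lem:dtn} this is also the trace of $\vr\nabla\Lambda v_1$, where $v_1:=\pi\vr Eb\in Y$. After subtracting $v_1$ we may thus assume $\vr\nabla q\in H_{1,1/4}$. By Lemma~\ref{lem:spaces}(b) we then have $q-Ec\in H_{2,1/4}$ for some $c\in H^{1/4}$. The function $\hat U:=U+zEc$ has the same boundary values as $U$, and
\[
\vr^2\Delta\hat U\in H_{2,5/4},\qquad\vr\partial_z\hat U|_\Omega\in H_{2,5/4}.
\]
Local regularity and Lemma~\ref{lem:iso} give $\hat U\in\mathring H_{7/2,1/4}$. The $Z$-derivatives of both data lie in $H_{1,1/4}$, and $\vr^2[Z,\Delta]\hat U\in H_{0,1/4}$. Applying Lemma~\ref{lem:iso} to difference quotients along the flow of $Z$, we obtain $Z\hat U\in H_{2,1/4}$. Consequently
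\[
(D^2+\partial_\theta^2)\hat U=\vr^2\big(\Delta+\kappa m^{-1}\partial_x-m^{-1}\partial_y\,m^{-1}\partial_y\big)\hat U\in H_{0,5/4}\quad\mbox{near }\Gamma .
\]
Lemma~\ref{lem:hardy}(b) provides $\sigma\in L^2(\Gamma)$ with $\hat U-\sigma S_{1/2}\in H_{0,5/4}$ near $\Gamma$. Estimate \eqref{trace} with $f=\frac2\pi\vr^{-1/2}\int_0^\pi\hat U\cos\frac\theta2\,\d\theta$ and $\gamma=\frac34$ shows that $\sigma\in H^{3/4}$. Hence $\hat U-S_{1/2}E\sigma\in H_{0,5/4}$. By \eqref{residual} and local regularity this function lies in $H_{7/2,5/4}$, so its restriction to $\Omega$ lies in $H_{3,5/4}\subset Y$.
\end{proof}

\subsection{Coercivity and the analytic semigroup}
Our energy space is $\cE:=\vr^{-1/2}EH^{1/2}(\Gamma)\oplus H_{1/2,0}(\Omega)$. It is densely embedded in $\cH$.

\begin{lemma}\label{lem:interp}
We have $[\cH,\cE]_{2/3}=\cY_0$.
\end{lemma}
\begin{proof}
The left-hand side contains $[H_{-1,-3/4},H_{1/2,0}]_{2/3}=H_{0,-1/4}$. The map $\vr^{-1/2}E$ sends $H^{-1/4}$ to $\cH$ and $H^{1/2}$ to $\cE$, hence $H^{1/4}$ to $[\cH,\cE]_{2/3}$. This proves one inclusion.

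For the other we eliminate the singular term by a scaling-invariant operator. The map $\omega\mapsto\vr\nabla(\vr^{1/2}\omega)$ sends $\cH$ to $H_{-2,-1/4}$ and $\cE$ to $H_{-1/2,1/2}$. It therefore sends $[\cH,\cE]_{2/3}$ to $H_{-1,1/4}$. Moreover $[\cH,\cE]_{2/3}\subset H_{0,-3/4}$, because $\cE\subset H_{1/2,-3/4}$. Lemma~\ref{lem:spaces}(b) with $k=0$ gives $\vr^{1/2}\omega\in T_{0,1/4}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lin}]
We construct a generator from a coercive form, determine its domain, and compare it with $\cL$.

\subsubsection*{The form}
By Lemma~\ref{lem:lift}(a), every $\omega\in\cE$ splits uniquely as $\omega=M\ell+u$ with $\ell\in H^{1/2}$ and $u\in H_{1/2,0}$. Let $U\in\mathring H_{1,0}$ be the harmonic extension of $u$. Then $\|\nabla U\|_{L^2}+\|\ell\|_{H^{1/2}}$ is an equivalent norm on $\cE$. We define
\[
\mathfrak a(\omega,\omega'):=\int_\HH\nabla U\cdot\nabla\overline{U'}+\frac\pi2\int_\Gamma N\ell\;\overline{\ell'}-\int_\HH U\,\Delta M\overline{\ell'} .
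\]
By Lemma~\ref{lem:lift}(a), the last integral is $\lesssim\|\nabla U\|_{L^2}\|\ell'\|_{H^{1/4}}$. The map $\cE\ni\omega\mapsto\ell\in H^{1/4}$ is compact and the embedding $\cE\subset\cH$ is injective. Hence $\|\ell\|_{H^{1/4}}\le\eps\|\omega\|_\cE+C_\eps\|\omega\|_\cH$ for every $\eps>0$. It follows that $\mathfrak a$ is bounded and that
\[
\operatorname{Re}\mathfrak a(\omega,\omega)+C\|\omega\|_\cH^2\gtrsim\|\omega\|_\cE^2 .
\]

Equip $\cH$ with the inner product $\int_\Omega(\cJ^{-1}f)\overline{f'}$, and let $\cA$ be the operator associated with $\mathfrak a$ in the triple $\cE\subset\cH\subset\cE'$. For large $\operatorname{Re}\lambda$, the resolvent $(\lambda+\cA)^{-1}$ has norm $\lesssim|\lambda|^{-1}$ on $\cH$ and is uniformly bounded from $\cE'$ to $\cE$. Because $\lambda(\lambda+\cA)^{-1}=1-(\lambda+\cA)^{-1}\cA$, it has norm $\lesssim|\lambda|^{-1}$ on $\cE$ too. By Lemma~\ref{lem:interp} the same bound holds on $\cY_0$.

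\subsubsection*{The domain}
We claim that the part of $\cA$ in $\cY_0$ has domain $\cY_1$. The relation $\cA\omega=\cJ q$ means $\mathfrak a(\omega,\omega')=\int_\Omega q\,\overline{\omega'}$ for all $\omega'\in\cE$. Choosing $\ell'=0$ and $u'=0$ in turn, we see that it is equivalent to
\begin{equation}\label{weak}
-\partial_zU=q\ \mbox{ weakly on }\Omega,\qquad\frac\pi2\int_\Gamma N\ell\;\ell'-\int_\HH U\Delta M\ell'=\int_\Omega q\,M\ell'\quad\mbox{for all }\ell'\in H^{1/2}.
\end{equation}
Suppose that $\cJ q\in\cY_0$. By Lemmas~\ref{lem:lub} and~\ref{lem:elast}, $u$ has the form \eqref{uform}. Comparing \eqref{weak} with \eqref{green} gives $N\ell=\sigma\in H^{3/4}$, and so $\ell\in H^{7/4}$. Lemma~\ref{lem:lift}(b) now shows that $\omega\in\cY_1$.

Conversely, let $\omega\in\cY_1$. By Lemma~\ref{lem:lift}(b), $u=\omega-M\ell$ has the form \eqref{uform} with $\sigma=N\ell$. Then \eqref{green} shows that \eqref{weak} holds with $q=\Lambda u$, and $\cJ q\in\cY_0$ by \eqref{divergence}. This proves the claim. Since $\cY_1$ is dense in $\cY_0$, the operator $-\cA$ generates an analytic semigroup on $\cY_0$.

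\subsubsection*{Conclusion}
For $\omega\in\cY_1$ we have
\[
\cL\omega+\cA\omega=\nabla\cdot\big(w_*^3\nabla\Lambda M\ell\big)+\Lambda u .
\]
By Lemma~\ref{lem:lift}(c) and \eqref{divergence}, the first term is bounded in $\cY_0$ by $\|\ell\|_{H^{3/4}}$, and the second is bounded in $H_{2,-1/8}$. Hence $\cL+\cA:\cY_1\to\cY_0$ is compact. A compact perturbation between Hilbert spaces has relative bound zero, so $\cL$ generates an analytic semigroup with the same domain.
\end{proof}

\section{The nonlinear problem}\label{sec:non}
\subsection{Well-posedness and time weights}
Let $\Phi_s$ be the flow of $Z$. It preserves $x$, $z$, $\vr$, and $\Sigma$, and it commutes with $E$. It therefore acts as a strongly continuous group on $\cX_0$ and on $\cX_1$. Its generator $Z$ is bounded from $\cX_1$ to $\cX_0$. We put $\cF^s(\Xi):=\cF(\Xi\circ\Phi_{-s})\circ\Phi_s$.

\begin{proposition}\label{prop:non}
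The map $(s,\Xi)\mapsto\cF^s(\Xi)$ is smooth from a neighborhood of $(0,\Xi_*)$ in $\R\times\cX_1$ to $\cX_0$. The operator $\Psi\cF'(\Xi_*)-\cL\Psi:\cX_1\to\cY_0$ is compact.
\end{proposition}

We postpone the proof to Section~\ref{ss:nonest} and first draw the consequences. We use the following result on fully nonlinear parabolic equations \cite[Th.~8.1.1 and Sec.~8.3]{lun}, which rests on maximal regularity in time-weighted H\"older spaces. Let $\mathcal B_1\subset\mathcal B_0$ be densely embedded Banach spaces. Let $\mathcal G(\Xi,\zeta)\in\mathcal B_0$ be smooth near $(\Xi_*,\zeta_*)\in\mathcal B_1\times\R^n$, and suppose that $\partial_\Xi\mathcal G(\Xi_*,\zeta_*)$ with domain $\mathcal B_1$ generates an analytic semigroup on $\mathcal B_0$. Then there is $T>0$ such that, for all data and parameters near $(\Xi_*,\zeta_*)$, the equation $\partial_t\Xi=\mathcal G(\Xi,\zeta)$ has a solution in $C([0,T];\mathcal B_1)\cap C^1([0,T];\mathcal B_0)$ that depends smoothly on them.

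\begin{proof}[Proof of Theorem~\ref{th:wp}]
By Propositions~\ref{prop:lin} and~\ref{prop:non}, $\cF'(\Xi_*)$ generates an analytic semigroup on $\cX_0$ with domain $\cX_1$. This gives existence and smooth dependence. After decreasing $T$ and $\eps$, the solution stays in the interior of any prescribed small ball around $\Xi_*$. By \eqref{L4} we have $|a-a_*|\lesssim\|v-v_*\|_Y$, so the opening remains positive.

On this ball $\cF-\cF'(\Xi_*)$ has a small Lipschitz constant from $\cX_1$ to $\cX_0$. Generators of analytic semigroups on Hilbert spaces have maximal $L^2$-regularity \cite{des}. Hence the difference of two solutions with the same data vanishes in $L^2(0,t;\cX_1)$ as long as both stay in the ball. By continuity they agree on $[0,T]$.

For \eqref{weights} we consider, with parameters $(\lambda,\zeta)$ near $(1,0)$, the system
\[
\partial_t\tilde\Xi=\lambda\cF^s(\tilde\Xi)+\zeta Z\tilde\Xi,\qquad\partial_ts=\zeta,\qquad(\tilde\Xi,s)|_{t=0}=\big(\Xi^{(0)}\circ\Phi_{s_0},s_0\big).
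\]
The quoted result applies to it with $\mathcal B_i=\cX_i\times\R$. Undoing the shift and the rescaling of time turns $\tilde\Xi$ into a solution of \eqref{cauchy}. After decreasing $T$ and $\eps$ once more, uniqueness gives
\[
\tilde\Xi(t)=\Xi(\lambda t)\circ\Phi_{s_0+\zeta t}.
\]
Take $s_0=0$. Then $\tilde\Xi\in C([0,T];\cX_1)$ is smooth in $(\lambda,\zeta)$, and $\partial_\lambda^i\partial_\zeta^j\tilde\Xi=t^{i+j}\partial_t^iZ^j\Xi$ at $(1,0)$. If $Z\Xi^{(0)}\in\cX_1$, the data are differentiable in $s_0$, which gives the last assertion.
\end{proof}

\subsection{Nonlinear estimates}\label{ss:nonest}
\begin{proof}[Proof of Proposition~\ref{prop:non}]
We go through the ingredients of \eqref{defF} in turn.

\subsubsection*{The transformation}
Let $\gamma\in\{\frac58,\frac34\}$, and let $h$ be small in $H^{1+\gamma}$. Since $H^\gamma(\Gamma)$ is an algebra, $\mu_h-1\in H^\gamma$ depends smoothly on $h$. By Lemma~\ref{lem:spaces}(a) the functions $\partial_\vr Eh$ and $\vr\nabla E(\mu_h-1)$ lie in $H_{4,\gamma}$, while $\partial_yEh=E\partial_yh$. Hence $\nabla X-I\in T_{4,\gamma}$ depends smoothly on $h$.

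On $\Gamma$, the vector $\partial_yX$ is tangent to the front, $\partial_xX=-\mu_h\n$, and $\n\cdot\nu=\mu_h^{-1}$. Therefore $G^T\nabla x=-\nu$ on $\Gamma$. The horizontal part of $X$ is even in $z$. So $X$ is $\gamma$-admissible.

Furthermore,
\[
X'(h)c=\big(Ec-xE(c_1\partial_yc+c_0c)\big)\n ,
\]
where $c_0,c_1\in H^{3/4}$ depend smoothly on $h\in H^{7/4}$ and vanish at $h=0$. Since $H^{3/4}$ multiplies $H^{-3/4}$, the operator $X'(h):H^{1/4}\to T_{0,1/4}$ is smooth in $h$. The trace of $X'(h)c$ is $c\,\n$.

\subsubsection*{Smoothness}
For $v\in Y$ we have $\nabla v\in T_{2,1/4}$ with trace $b\nabla x$, where $b:=(v/\vr)|_\Gamma$. Thus $a$ and $e$ belong to $T_{2,3/4}+\vr^{1/2}T_{2,1/4}$. They multiply $T_{l,1/4}$ for $l\le2$, and they multiply traces by $1$ and $-\frac12\nu$, respectively.

We apply Lemma~\ref{lem:dtn} to the two summands of $\vr^{-1/2}e=\frac12\vr^{-1/2}G^T\nabla\vr+G^T\nabla v$. It shows that $\VV\in T_{1,1/4}$ depends smoothly on $\Xi$ and has trace $\pi^{-1}b\,\nu$. This is the formula for $V$ used in Section~\ref{ss:trafo}.

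The bracket in \eqref{defF2} is now a smooth function of $\Xi$ with values in $T_{0,1/4}$. Its trace is $-\frac12(\mu_h^{-1}\cF_1-\pi^{-1}b)=0$. Hence $\cF$ is smooth with values in $\cX_0$.

The map $\cF^s$ is given by the same formulas with $X$ replaced by
\[
\Phi_s+\big(Eh-xE(\mu_h-1)\big)\,\n\circ\Phi_s
\]
and with $\kappa(\cdot+s)$ in the definition of $\mu_h$. These maps are admissible. They are smooth in $(s,h)$, because only smooth functions are shifted. The preceding argument thus applies to $\cF^s$ as well.

\subsubsection*{The linearization}
A dot denotes the derivative at $\Xi_*$ in the direction $(h,v)\in\cX_1$, and $\equiv$ denotes equality up to a compact operator. Let $(h,v)\rightharpoonup0$ weakly in $\cX_1$. We make three observations.
\begin{itemize}
\item[(i)] We have $h\to0$ in $H^{13/8}$. Using $\gamma=\frac58$, we see that $\dot G\to0$ in $T_{4,5/8}$ and that the derivative of $\vr\Lambda_X(G^T\nabla v_*)$ tends to zero in $T_{1,1/4}$.
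\item[(ii)] Let $l\le1$. The products of $\vr^{-1/2}v$ and $\vr^{1/2}\nabla v$ with a fixed element of $T_{l,1/4}$ are bounded in $H_{l,3/8}$ and tend to zero in $H^l_{\mathrm{loc}}(\Omega)$. Hence they tend to zero in $H_{l,1/4}$.
\item[(iii)] For fixed $c\in H^{1/4}$ we have $\dot c_1\partial_yc+\dot c_0c\to0$ in $H^{-3/4}$. This is clear for smooth $c$ and follows in general by approximation.
\end{itemize}
So every term in which the dot falls on $a$, on $X'(h)$, or on the factors $e$ and $G$ displayed in \eqref{defF2} is compact. As maps into $\cY_0$, this leaves
\begin{equation}\label{linF}
\dot\cF_2-(\n\cdot\nabla w_*)\,E\dot\cF_1\equiv-\nabla\cdot(w_*\dot\VV).
\end{equation}
The left-hand side is $\equiv\Psi\dot\cF$, since $\nabla v_*$ is bounded and $E:H^{1/4}\to H_{0,-1/4}$ is compact.

It remains to differentiate $\Lambda_X(G^T\nabla f)=(\nabla\Lambda(f\circ X^{-1}))\circ X$ for $f=\vr^{1/2}$. Let $h$ be smooth. Then $f\circ X^{-1}$ is differentiable in $L^1(\R^d)$ and in $C^\infty_{\mathrm{loc}}(\Omega)$, with derivative $-Eh\,\n\cdot\nabla f$. Therefore
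\begin{equation}\label{shape}
\big(\Lambda_X(G^T\nabla f)\big)^{\textstyle\cdot}=-\nabla\Lambda\big(Eh\;\n\cdot\nabla f\big)+Eh\,(\n\cdot\nabla)\nabla\Lambda f\quad\mbox{in }\Omega ,
\end{equation}
and this extends to $h\in H^{7/4}$ by density. By the transmission property of $\Lambda$, we have $\Lambda f\in C^\infty(\overline\Omega)$ for all $f\in\vr^{1/2}C^\infty(\overline\Omega)$ \cite[Sec.~2]{gru}. Hence the last term of \eqref{shape} is compact. Adding the contribution $\nabla\Lambda v$, we obtain $\dot\VV\equiv-w_*^2\nabla\Lambda\Psi(h,v)$ in $T_{1,1/4}$. With \eqref{linF} this gives $\Psi\dot\cF\equiv\cL\Psi(h,v)$.
\end{proof}

\subsection{The singular expansion}
\begin{proof}[Proof of Theorem~\ref{th:exp}]
We work on a compact time interval in $(0,T]$. By \eqref{weights}, $h$ is smooth in $(t,y)$. For smooth $c$, the difference $Ec-c$ vanishes to infinite order at $\Gamma$. So $X$ is smooth up to $\Gamma$.

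\subsubsection*{Scaling-invariant derivatives of all orders}
In this step, $p$ and the Poisson extension $W$ of $w$ are pulled back by $X$. We write $f\in\cS_{k,\alpha}$ if each $\partial_t^iZ^jf$ is bounded in $H_{k,\alpha}$ uniformly in $t$. By \eqref{weights}, $v\in\cS_{3,3/4}$. The function $\tilde W:=W-\chi(\vr)S_{1/2}$ solves a Dirichlet problem whose data are controlled by $v$ and \eqref{residual}. Lemma~\ref{lem:iso} and a Neumann series, with $t$ and the shift $s$ as smooth parameters, give $\tilde W\in\cS_{7/2,3/4}$. Hence $p=-\partial_z\tilde W\in\cS_{2,-1/4}$.

Suppose that $v\in\cS_{k,3/4}$ for some $k\ge3$. By Sobolev's inequality in $y$, the norms $\|\partial_t^iZ^ja\|_{k,Q}$ are bounded uniformly in $Q$. Equation \eqref{hf1} reads
\[
\vr^{1/2}\nabla\cdot\big(\vr^{3/2}a^3A\nabla p\big)=\det(\nabla X)\big(\vr^{1/2}(\partial_tv-\Sigma)-e\cdot\partial_tX\big)\in\cS_{k-1,-1/4}.
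\]
Local regularity and induction on $i+j$ give $p\in\cS_{k,-1/4}$. Local regularity for the problem with Neumann data $p$ on $\Omega$ then gives $\tilde W\in\cS_{k+3/2,3/4}$, so that $v\in\cS_{k+1,3/4}$. These bounds therefore hold for all $k$. In particular $w$ is smooth inside the crack.

\medskip

From now on, $x$, $y$, $\vr$, and $\theta$ refer to the smooth moving front $\Gamma(t)$, parametrized smoothly over $\Gamma$. The metric is $\d x^2+m^2\d y^2+\d z^2$ with a smooth $m>0$, and $\partial_xm/m=-\kappa$ at $x=0$. Let $\cO^\alpha$ be the class of functions near the front all of whose derivatives with respect to $\partial_t$, $\partial_y$, $D$, $\partial_\theta$ are $O(\vr^{\alpha'})$ for every $\alpha'<\alpha$. It is invariant under smooth changes of coordinates that preserve the front. The first step thus shows
\begin{equation}\label{start}
W-S_{1/2}\in\cO^{3/4},\qquad p\in\cO^{-1/4}.
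\end{equation}
Let $\cP^\alpha$ be the sum of $\cO^\alpha$ and the span of all $c(t,y,\theta)\vr^{j/2}(\ln\vr)^l$ with $c$ smooth, $j\in\Z$, and $l\in\N_0$. For $\lambda\in\frac12\Z$ and $f$ smooth in $\{\vr>0\}$,
\begin{equation}\label{integrate}
(D-\lambda)f\in\cP^\alpha\quad\Longrightarrow\quad f\in\cP^\alpha .
\end{equation}
To see this, integrate the explicit terms exactly. Integrate the remainder from $0$ if $\lambda<\alpha$, and from a fixed positive radius otherwise.

\subsubsection*{Induction on the order}
We show that $W\in\cP^\alpha$ with $\alpha\in\frac34+\frac12\N_0$ implies $W\in\cP^{\alpha+1/2}$. By \eqref{start} and Taylor's formula, $x^{-n/2}w^n\in\cP^{\alpha-1/2}\cap\cO^0$ for every $n\in\Z$. Also $p=-x^{-1}\partial_\theta W|_{\theta=0}\in\cP^{\alpha-1}$. The time derivative at a fixed point of space becomes $\partial_t+V\partial_x+c\,\partial_y$ with a smooth $c$. Hence \eqref{hf1} takes the form
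\[
\partial_x\big(m(w^3\partial_xp-Vw)\big)=F:=m(\partial_t+c\,\partial_y)w-Vw\,\partial_xm-\partial_y\big(m^{-1}w^3\partial_yp\big).
\]
Derivatives in $t$ and $y$ preserve our classes, so $F\in\cP^\alpha\cap\cO^{1/2}$. By \eqref{start}, $w^3\partial_xp-Vw$ vanishes at $x=0$. Integration gives
\begin{equation}\label{pressure}
\partial_xp-Vw^{-2}=m^{-1}w^{-3}\int_0^xF\,\d x'\in\cP^{\alpha-1/2}\cap\cO^0 .
\end{equation}
Thus $Dp\in\cP^{\alpha-1/2}$, and $p\in\cP^{\alpha-1/2}$ by \eqref{integrate}. It follows that both right-hand sides in
\begin{equation}\label{strip}
(D^2+\partial_\theta^2)W=-\vr^2m^{-1}\big((\partial_xm)\partial_x+\partial_y\,m^{-1}\partial_y\big)W,\qquad\partial_\theta W|_{\theta=0}=-xp
\end{equation}
belong to $\cP^{\alpha+1/2}$.

As in \cite{g}, we choose a polynomial $P$ with zeros in $\frac12\Z$ such that $P(D)$ annihilates the explicit terms of these right-hand sides. The operator $P(D)$ commutes with $D^2+\partial_\theta^2$ and with the boundary conditions. So $P(D)W$ solves the same problem with data in $\cO^{\alpha+1/2}$. We apply Lemma~\ref{lem:hardy}(b) to it and to its derivatives in $t$ and $y$, with $\alpha_1=\frac14$ and any $\alpha_2$ slightly below $\alpha+\frac12$. The coefficients $\sigma_\lambda$ are then smooth. The remainder belongs to $\cO^{1/2}$ and to all these $H_{0,\alpha_2}$, so it lies in $\cO^{\alpha+1/2}$ by interpolation on dyadic shells. Thus $P(D)W\in\cP^{\alpha+1/2}$, and \eqref{integrate} gives $W\in\cP^{\alpha+1/2}$. Restriction to $\theta=0$ proves \eqref{expansion}.

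\subsubsection*{The first coefficients}
Let $W_\lambda$ collect the terms of $W$ that carry the power $\vr^\lambda$. It is determined by the terms of the same order in \eqref{strip}, up to a multiple of $\vr^\lambda\cos\lambda\theta$ when $\lambda\in\frac12+\N_0$. This follows by expanding in $\theta$ as in the proof of Lemma~\ref{lem:hardy}.

We have $W_{1/2}=S_{1/2}$, so \eqref{pressure} gives $p-V\ln x-p_0\in\cO^{1/2}$. Therefore
\[
W_1=V\big(x(\pi-\theta)-z\ln\vr\big)+(V-p_0)z ,
\]
which equals $\pi Vx$ at $\theta=0$. Inserting this into \eqref{pressure} produces the term $-4\pi V^2x^{1/2}$ in $p$, with a remainder in $\cO^1$. At the next order, $(\partial_x^2+\partial_z^2)W_{3/2}=\kappa\,\partial_xS_{1/2}$, and $\partial_\theta W_{3/2}=4\pi V^2x^{3/2}$ at $\theta=0$. Hence
\[
W_{3/2}=\tfrac83V^2\vr^{3/2}\big(\cos\tfrac{3\theta}2\,\ln\vr+(\pi-\theta)\sin\tfrac{3\theta}2\big)+\tfrac\kappa2xS_{1/2}+\sigma_{3/2}\,\vr^{3/2}\cos\tfrac{3\theta}2 .
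\]
This proves \eqref{tip}.
\end{proof}

\subsection{Stability of the penny-shaped crack}
\begin{proof}[Proof of Theorem~\ref{th:stab}]
Let $(r,y)$ be polar coordinates in the disc, and take $\vr$ rotationally symmetric. We use the classical identities (see \cite[Sec.~1]{dkk})
\begin{equation}\label{classical}
\Lambda\sqrt{1-r^2}=\frac\pi2,\qquad\Lambda\psi_j=0\quad\mbox{in }\Omega,\qquad\mbox{where }\psi_j:=\frac{r^{|j|}e^{ijy}}{\sqrt{2(1-r^2)}},\ j\in\Z .
\end{equation}
For the cracks \eqref{penny} close to $w_*$, the functions $h$ and $\vr^{-3/2}v$ are smooth up to $\Gamma$ and depend smoothly on $(R,\xi)$. These cracks thus form a three-dimensional manifold of equilibria in $\cX_1$.

\subsubsection*{The spectrum}
At $\Xi_*$ we have $\VV=0$ and $\cF=0$, so \eqref{linF} is an exact identity. Formula \eqref{shape} holds for $f=w_*$, and its last term vanishes. Hence the injective map $(h,v)\mapsto\omega:=v-Eh\,\partial_rw_*$ turns $\cF'(\Xi_*)$ into
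\[
\omega\mapsto\nabla\cdot(w_*^3\nabla q),\qquad q:=\Lambda\omega .
\]
The operator $\cF'(\Xi_*)$ has compact resolvent and commutes with rotations. We may therefore treat each angular mode $h=\hat he^{ijy}$ separately.

Since $-\partial_rw_*=r/\sqrt{2(1-r^2)}$, the function $u:=\omega-\hat h\psi_j$ has the form \eqref{uform} with $\sigma=\frac12(|j|-1)h$, and $q=\Lambda u$. The Poisson extension of $\psi_j$ differs from $M(\frac12e^{ijy})$ by an element of $\mathring H_{2,0}$. The proof of \eqref{green} thus applies to it and gives $\int_\Omega q\,\overline{\psi_j}=\frac{\pi^2}4(|j|-1)\hat h$. Consequently,
\[
\mathcal Q(\omega):=\int_\Omega q\,\overline\omega=\|\nabla U\|_{L^2}^2+\frac{\pi^2}4(|j|-1)|\hat h|^2 .
\]
The factor $|j|-1$ is the one computed by Gao and Rice \cite{gr}.

Clearly $\mathcal Q\ge0$ for $j\ne0$. Let $j=0$ and $\int\omega=0$. Then $|\int u|=\sqrt2\,\pi|\hat h|$. By \eqref{classical} and the Cauchy--Schwarz inequality,
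\[
\Big|\int_\Omega u\Big|^2\le\|\nabla U\|_{L^2}^2\int_\Omega\frac2\pi\sqrt{1-r^2}=\frac43\|\nabla U\|_{L^2}^2 .
\]
So $\|\nabla U\|_{L^2}^2\ge\frac32\pi^2|\hat h|^2$, and $\mathcal Q(\omega)>0$ unless $\omega=0$.

Let $\omega$ be an eigenfunction with eigenvalue $\lambda\ne0$. Testing with $1$ and with $\overline q$, both of which lie in $H_{1,-1/4}$, we obtain $\int\omega=0$ and
\[
\lambda\,\mathcal Q(\omega)=-\int_\Omega w_*^3|\nabla q|^2<0 .
\]
Hence $\lambda$ is real and negative.

On the kernel, $q$ is constant. For $j\ne0$ this forces $u=0$ and $\sigma=0$, which leaves only the multiples of $\psi_{\pm1}$. For $j=0$, the constant $q$ determines $u$, and then $h=-2\sigma$. The kernel thus has dimension at most three and equals the tangent space of the manifold of equilibria.

Finally, suppose that $\nabla\cdot(w_*^3\nabla q)=\omega_0$ lies in the kernel. If $j=0$, then $\int\omega_0=0$. Since $\Lambda\omega_0$ is constant, this gives $\mathcal Q(\omega_0)=0$, so $\omega_0=0$. If $|j|=1$, then $\int q\,\overline{\psi_j}=0$ gives $\int w_*^3|\nabla q|^2=0$, and again $\omega_0=0$. So the eigenvalue $0$ is semisimple.

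\subsubsection*{Conclusion}
We finish with the usual argument for normally stable equilibria, cf.~\cite{psz}. By Theorem~\ref{th:wp}, the time-$T$ map is smooth near $\Xi_*$ in $\cX_1$. Its derivative $e^{T\cF'(\Xi_*)}$ is the identity on the kernel. On the spectral complement it is a strict contraction in an equivalent norm.

Choose local coordinates $(\Xi_c,\Xi_s)$ adapted to this splitting, in which the equilibria \eqref{penny} form the set $\{\Xi_s=0\}$. The time-$T$ map fixes every point of this set. Near $\Xi_*$, the image $(\Xi_c^+,\Xi_s^+)$ therefore satisfies
\[
\|\Xi_s^+\|\le\vartheta\|\Xi_s\|,\qquad\|\Xi_c^+-\Xi_c\|\lesssim\|\Xi_s\|
\]
with some $\vartheta<1$. For data close enough to $\Xi_*$, the iterates remain in this neighborhood and converge geometrically to an equilibrium. Smooth dependence on the data on $[0,T]$ extends the convergence to all times.
\end{proof}

\end{document}
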